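# Belyakov's formula for the ground state of a dilute Fermi gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to order $(k_F\mathfrak a)^2$, the momentum distribution in the ground state of the dilute spin-½ Fermi gas in three dimensions and in the thermodynamic limit. It is given by the formula that Belyakov derived by perturbation theory in 1961, previously justified only for a trial state. Our result holds for every ground state and every repulsive radial potential of finite range, including hard spheres. The convergence is in $\ell^1$, outside a shell around the Fermi surface whose relative width vanishes with the density. We also obtain the corresponding part of the imaginary-time Green function, the drop $1-4\pi^{-2}\log 2\,(k_F\mathfrak a)^2$ of the occupation across the shell, and Tan's $|q|^{-4}$ tail.

## 1. Introduction and main result

### 1.1. Introduction

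We study spin-½ fermions on the three-dimensional torus $\mathbb T$ of side $L$, with Hamiltonian

$$H=\sum_j(-\Delta_{x_j})+\sum_{i<j}V(x_i-x_j).\tag{1.1}$$

The potential $V:\mathbb R^3\to[0,\infty]$ is measurable and radial, and vanishes for $|x|>R_0$. Hard cores are allowed. The scattering length is denoted by $\mathfrak a$, and satisfies $\mathfrak a\le R_0$.

For $M=(M_\uparrow,M_\downarrow)$, let $\mathcal H_M$ be the space of antisymmetric wave functions with $M_\sigma$ particles of spin $\sigma$. Let $\mathfrak h$ be the quadratic form of (1.1). Its domain $\mathcal D_M\subset\mathcal H_M$ consists of the $H^1$ functions with finite potential energy. The *ground state energy* $E_M$ is the minimum of $\mathfrak h$ over normalized vectors, and a *ground state* is any minimizer.

We take particle numbers $N=N(L)$ with $N_\sigma/L^3\to\rho_\sigma>0$, and put

$$k_\sigma=(6\pi^2\rho_\sigma)^{1/3},\qquad k_F=\max_\sigma k_\sigma,\qquad \rho=\rho_\uparrow+\rho_\downarrow,\qquad \varepsilon=k_FR_0 .$$

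The dilute limit $\varepsilon\to0$ is taken after $L\to\infty$.

Without interaction, the particles fill the Fermi balls $B_\sigma=\{p\in\mathbb R^3:|p|\le k_\sigma\}$. We write $\Psi_{FS}$ for the Slater determinant of all plane waves of spin $\sigma$ with momentum in $B_\sigma\cap\mathbb T^*$, where $\mathbb T^*=(2\pi/L)\mathbb Z^3$.

With interaction, Lieb, Seiringer and Solovej [LSS, Theorem 1] proved that at low density

$$\lim_{L\to\infty}\frac{E_N}{L^3}=\frac35\sum_\sigma k_\sigma^2\rho_\sigma+8\pi\mathfrak a\rho_\uparrow\rho_\downarrow+O\big(\mathfrak a\rho^2(\mathfrak a\rho^{1/3})^{1/13}\big).\tag{1.2}$$

The limit does not depend on the boundary conditions, and the constant depends on $V$ only through $R_0/\mathfrak a$. The error was improved in [FGHP, La]. The next term, predicted by Huang and Yang, was established for a class of potentials without hard core by Giacomelli, Hainzl, Nam and Seiringer [GHNS1, GHNS2]. Of these results we use only the upper bound in (1.2) for hard spheres.

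Much less is known about the ground state itself. Energy estimates bound the number of particles outside the Fermi balls, but they have not identified the distribution of those particles. A prediction for it goes back to Czyż and Gottfried [CG] and Belyakov [Be].

Benedikter, Giacomelli, Lauritsen and Lill [BGLL] recently proved this prediction for the trial state of [GHNS1], with $V\in L^2$. They left the true ground state open, pointing to the vanishing spectral gap as the obstacle. This is the problem we address.

*Remark 1.* For the mean-field Fermi gas on a fixed torus, momentum distributions of trial states were computed by Benedikter and Lill [BL] and, for singular potentials, by Ou Yang [OY]. Our strategy has parallels with [OY]. That paper uses the gap between lattice momenta inside and outside the Fermi ball, which closes in the thermodynamic limit. For the dilute Bose gas of hard spheres, the counterpart of our problem is treated in [Op].

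### 1.2. Belyakov's formula

Let $a_{q\sigma}$ annihilate the plane wave $L^{-3/2}e^{iq\cdot x}$ of spin $\sigma$, and define

$$\tilde a_{q\sigma}=\begin{cases}a_{q\sigma},&q\notin B_\sigma,\\ a_{q\sigma}^*,&q\in B_\sigma,\end{cases}\qquad e_\sigma(q)=\big||q|^2-k_\sigma^2\big| .$$

Let $K=H-E_M\ge0$ be the operator associated with $\mathfrak h-E_M$ in the closure of $\mathcal D_M$. For $t>0$ put $P_t=e^{-tK}$, extended by zero on the orthogonal complement of $\mathcal D_M$, and put $P_0=1$. For a normalized ground state $\Psi\in\mathcal H_N$ we consider

$$n_\sigma(q)=\|\tilde a_{q\sigma}\Psi\|^2,\qquad G_\sigma(q,t)=\langle\tilde a_{q\sigma}\Psi,P_t\tilde a_{q\sigma}\Psi\rangle .\tag{1.3}$$

Thus $n_\sigma(q)=G_\sigma(q,0)$ is the occupation of the mode $q$ by a particle if $q\notin B_\sigma$, and by a hole if $q\in B_\sigma$.

Given $q,p,p'\in\mathbb R^3$, write $q'=p+p'-q$. For spins $\sigma,\tau$, let $\Sigma_{\sigma\tau}(q)$ be the set of pairs $(p,p')$ such that

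- $p\in B_\sigma$, $p'\in B_\tau$ and $q'\notin B_\tau$, in the case $q\notin B_\sigma$;
- $p\notin B_\sigma$, $p'\notin B_\tau$ and $q'\in B_\tau$, in the case $q\in B_\sigma$.

On this set put $\omega=e_\sigma(p)+e_\tau(p')+e_\tau(q')$. With $\bar\sigma$ the spin opposite to $\sigma$, define

$$G^{\rm Bel}_\sigma(q,t)=\frac{\mathfrak a^2}{\pi^4}\int_{\Sigma_{\sigma\bar\sigma}(q)}\frac{e^{-t\omega}}{(e_\sigma(q)+\omega)^2}\,dp\,dp' .\tag{1.4}$$

Belyakov's formula is $n^{\rm Bel}_\sigma(q)=G_\sigma^{\rm Bel}(q,0)$. For $t>0$, (1.4) is the corresponding part of Galitskii's second-order Green function [Ga].

### 1.3. Main result

**Theorem 1.1.** *There are universal constants $\delta,\varepsilon_0,C>0$ such that the following holds if $\varepsilon\le\varepsilon_0$. For any choice of normalized ground states $\Psi\in\mathcal H_{N(L)}$, both spins $\sigma$, and $0\le t\le\varepsilon^{-\delta}k_F^{-2}$,*

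$$\limsup_{L\to\infty}\frac1{L^3}\sum_{\substack{q\in\mathbb T^*\\ e_\sigma(q)\ge\varepsilon^\delta k_F^2}}\big|G_\sigma(q,t)-G^{\rm Bel}_\sigma(q,t)\big|\le Ck_F^3\,\varepsilon^{2+\delta}.\tag{1.5}$$

*In particular, (1.5) holds for $n_\sigma-n_\sigma^{\rm Bel}$. Moreover, for $2\le\ell\le\varepsilon^{-1}$,*

$$\limsup_{L\to\infty}\frac1{L^3}\sum_{|q|\ge\ell k_F}n_\sigma(q)\le Ck_F^3\,\frac{\varepsilon^2}{\ell}.\tag{1.6}$$

For a fixed nonzero potential and a fixed ratio $\rho_\uparrow/\rho_\downarrow$, the sum of $n^{\rm Bel}_\sigma$ in (1.5) is of order $k_F^3\varepsilon^2$. The error is therefore smaller by a power of the density. We have not optimized $\delta$; the proof allows $\delta=1/25000$.

**Corollary 1.2.** *Fix $V$ with $\mathfrak a>0$, let $\rho_\uparrow=\rho_\downarrow$, and put $\eta=\varepsilon^{\delta/2}$. Let $\nu_\pm$ be the average of $\langle\Psi,a_{q\sigma}^*a_{q\sigma}\Psi\rangle$ over the lattice momenta with $\eta\le\pm(|q|^2/k_F^2-1)\le2\eta$. As $L\to\infty$ and then $\rho\to0$,*

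$$\nu_--\nu_+=1-\frac{4\log2}{\pi^2}(k_F\mathfrak a)^2+o\big((k_F\mathfrak a)^2\big),$$

$$\frac1{L^3}\sum_{|q|\ge k_F/\eta}n_\sigma(q)=(1+o(1))\int_{|q|\ge k_F/\eta}\frac{(4\pi\mathfrak a)^2\rho_\uparrow\rho_\downarrow}{|q|^4}\,\frac{dq}{(2\pi)^3}.$$

*Remark 2.* The absolute value in (1.5) is inside the sum. By Markov's inequality, $|n_\sigma(q)-n_\sigma^{\rm Bel}(q)|\le\varepsilon^{2+\delta/2}$ at all but a fraction $O(\varepsilon^{\delta/2})$ of the individual lattice momenta in $|q|\le2k_F$. We do not prove this at every momentum.

*Remark 3.* Inside the excluded shell we have only the rough bound of Lemma 2.1. Hence we do not obtain the asymptotics of the total number of excitations, and Corollary 1.2 does not assert a true discontinuity. Pairing is expected to remove that discontinuity on an exponentially small scale [KL]. The trial-state estimate of [BGLL] includes the shell and has a better exponent.

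**Strategy of proof.** In [OY], following [BL], a single-mode operator is commuted through a transformation that is quadratic in particle-hole pairs. This produces an explicit term, together with errors controlled by an occupation amplitude $\mathcal Q$. A rough bound on $\mathcal Q$ is then fed back into those errors.

Our proof resembles this scheme, with the ground state equation in place of the transformation. We show that $\tilde a_{q\sigma}\Psi\approx\pm Y_q\Psi$, where $Y_q$ creates three excitations. Up to cutoffs, $Y_q$ is the commutator of $\tilde a_{q\sigma}$ with the two-pair operator of first-order perturbation theory. Our $\mathcal Q$ is a mean over momenta rather than a supremum.

Three further ingredients handle the infinite volume and the hard core.

1. The energy of any state *above the ground state energy* controls its kinetic energy in each unit cube, uniformly in $L$ (Lemma 2.3).
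2. Creation and annihilation operators are dressed with a correlation factor. This turns $V$ into a soft potential of integral $8\pi\mathfrak a$ in their commutator with $H$ (Lemma 4.1).
3. Excitations propagate almost freely in imaginary time, in operator norm (Proposition 5.3).

The correlation factors are those of Jastrow and Dyson [Dy]. Dressed operators were used for energy bounds in [Br, CHN]. Equation (2.13) below is a pull-through formula in the sense of [Fr].

## 2. Preliminaries

### 2.1. Conventions

By scaling we set $k_F=1$, so that $V$ has range $\varepsilon$. The constants $C,c>0$ are universal. We always take $\varepsilon$ small, and $L$ large depending on $\varepsilon$ and on the sequence $N(L)$. We fix $\sigma$ and often omit it. The sector $M+1_\sigma$ has one more particle of spin $\sigma$ than $M$. We call $M$ *admissible* if $|M_\tau-N_\tau|\le2$ for both $\tau$; then $|M|\le L^3$.

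The operator $\tilde a_q^*P_t\tilde a_q$ commutes with translations. Hence $G(q,t)$ is a convex combination of the same quantities for ground states of definite total momentum. We therefore assume that $\Psi$, and every other ground state used below, has definite total momentum.

On $\mathcal D_M$ put $\mathfrak k=\mathfrak h-E_M\langle\cdot,\cdot\rangle$ and $\|\Phi\|_+^2=\mathfrak k(\Phi,\Phi)+\|\Phi\|^2$. Let $\|\cdot\|_-$ be the dual norm, so that $\|\Phi\|_-\le\|\Phi\|$. For $t,\lambda>0$, the spectral theorem gives

$$\|P_t\Phi\|_+\le(1+t^{-1/2})\|\Phi\|,\qquad\|(K+\lambda)^{-1}\Xi\|\le(\lambda^{-1}+\lambda^{-1/2})\|\Xi\|_- .\tag{2.1}$$

We write $a_\sigma(g)=\int\bar g(x)a_{x\sigma}\,dx$ and $\hat g(q)=\int g(x)e^{-iq\cdot x}dx$. We shall meet several operators and forms $X(g)$ that are antilinear in $g$ and covariant under translations. Put $X_q=X(L^{-3/2}e^{iq\cdot x})$, and let $X^\#$ stand for $X$ or $X^*$. For a ground state $\Psi$, the vectors $X_q^\#\Psi$ have distinct total momenta. Therefore, in both norms $\|\cdot\|$ and $\|\cdot\|_-$,

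$$\|X(g)^\#\Psi\|^2=L^{-3}\sum_q|\hat g(q)|^2\|X_q^\#\Psi\|^2 .\tag{2.2}$$

Fix a smooth $g_1\ge0$ with integral one, supported in $|x|<1/2$. For $\ell\ge1$ let $g_\ell(x)=\ell^3g_1(\ell x)$. Since $|\hat g_\ell(q)|\ge1/2$ for $|q|\le2\ell$,

$$L^{-3}\sum_{|q|\le2\ell}\|X_q^\#\Psi\|^2\le4\|X(g_\ell)^\#\Psi\|^2 .\tag{2.3}$$

Finally, $\square$ is a unit cube, $\square'$ is the concentric cube of side three, and $\mathcal N_{\square'}$ counts the particles in $\square'$. Integrals over particle configurations include the spin sums.

### 2.2. Useful estimates

**Lemma 2.1.** *If $M$ is admissible and $\Psi_M$ is a normalized ground state, then*

$$L^{-3}\sum_{q,\tau}e_\tau(q)\|\tilde a_{q\tau}\Psi_M\|^2\le C\varepsilon .\tag{2.4}$$

*Consequently,*

$$\mathcal Q:=\Big(L^{-3}\sum_{q,\tau}\|\tilde a_{q\tau}\Psi\|^2\Big)^{1/2}\le C\varepsilon^{1/4}.\tag{2.5}$$

*Proof.* The potential $V$ is at most the hard-sphere potential of range $\varepsilon$. So (1.2) gives $L^{-3}E_M\le\frac35\sum_\tau k_\tau^2\rho_\tau+C\varepsilon$. On $\mathcal H_M$, the kinetic energy equals

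$$\sum_{q,\tau}e_\tau(q)\tilde a_{q\tau}^*\tilde a_{q\tau}+\sum_\tau\Big(\sum_{q\in B_\tau\cap\mathbb T^*}|q|^2+k_\tau^2\big(M_\tau-|B_\tau\cap\mathbb T^*|\big)\Big).$$

The constant term is $L^3(\frac35\sum_\tau k_\tau^2\rho_\tau+o(1))$. Since $V\ge0$, (2.4) follows. For (2.5), use (2.4) where $e_\tau\ge\varepsilon^{1/2}$. The remaining momenta fill a volume at most $C\varepsilon^{1/2}$. ∎

**Lemma 2.2.** *If $|M|\le L^3$, then $E_M\le E_{M+1_\tau}\le E_M+C$.*

*Proof.* For the first inequality, drop the nonnegative terms that involve one given particle.

For the second, recall that a ground state $\Psi_M$ and a real symmetric Lipschitz function $\Theta$ satisfy

$$\mathfrak k(\Theta\Psi_M,\Theta\Psi_M)=\int|\nabla\Theta|^2|\Psi_M|^2 .\tag{2.6}$$

Let $d$ be the distance from $z\in\mathbb T$ to the nearest particle, and take $\Theta=\min\{1,(10d-2)_+\}$. Averaged over $z$, the probability that $d<0.3$ is at most $\frac{4\pi}3(0.3)^3<\frac12$. So $\|\Theta\Psi_M\|^2\ge\frac12$ for some $z$.

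Let $\phi$ be a translate of a fixed normalized smooth function, supported within distance $0.1$ of $z$. In the state $a_\tau^*(\phi)\Theta\Psi_M$, the new particle neither overlaps nor interacts with the others. The energy quotient is thus at most $E_M+\|\nabla\phi\|_2^2+200$. ∎

The next lemma rests on localization in Fock space; see [Le] for that technique.

**Lemma 2.3.** *Let $M$ be admissible. Uniformly in the position of the cube, every $\Phi\in\mathcal D_M$ satisfies*

$$\sum_i\int1_{\square'}(x_i)|\nabla_i\Phi|^2+\|(\mathcal N_{\square'}+1)^{5/6}\Phi\|^2\le C\|\Phi\|_+^2 .\tag{2.7}$$

*The ground state satisfies in addition*

$$\int e^{c\mathcal N_{\square'}}\Big(|\Psi|^2+\sum_i1_{\square'}(x_i)|\nabla_i\Psi|^2\Big)\le C .\tag{2.8}$$

*Proof.* Let $z$ be the centre of the cube. Put $w(x)=e^{-|x-z|}$, $\chi=\frac12w^{1/2}$ and $\vartheta=(1-\chi^2)^{1/2}$. Then $|\nabla\chi|^2+|\nabla\vartheta|^2\le\chi^2$.

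For a set $Z$ of particle labels, put $\Theta_Z=\prod_{i\in Z}\chi(x_i)\prod_{i\notin Z}\vartheta(x_i)$, so that $\sum_Z\Theta_Z^2=1$. Define

$$T=\sum_i\|\nabla_i(\chi(x_i)\Phi)\|^2,\qquad \nu=\sum_i\|\chi(x_i)\Phi\|^2 .$$

The IMS formula gives $\mathfrak h(\Phi,\Phi)\ge\sum_Z\mathfrak h(\Theta_Z\Phi,\Theta_Z\Phi)-\nu$.

In each summand, drop the interactions that involve $Z$. The function $\Theta_Z\Phi$ is antisymmetric in the remaining variables. By Lemma 2.2, their energy is at least $(E_M-C|Z|)\|\Theta_Z\Phi\|^2$. Summing over $Z$ yields

$$\mathfrak k(\Phi,\Phi)\ge T-C\nu .$$

The one-particle density matrix of $\Phi$ is bounded by $\|\Phi\|^2$. Hence, for $\kappa\ge1$,

$$T-\kappa\nu\ge-\|\Phi\|^2\operatorname{Tr}\big[\chi(\kappa+\Delta)_+\chi\big]\ge-C\kappa^{5/2}\|\Phi\|^2 .$$

Combining the last two inequalities gives, for every $\kappa\ge1$,

$$\sum_i\int w(x_i)\big(|\nabla_i\Phi|^2+\kappa|\Phi|^2\big)\le C\,\mathfrak k(\Phi,\Phi)+C_\kappa\|\Phi\|^2,\tag{2.9}$$

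with $C$ independent of $\kappa$. This bounds the first term in (2.7). It also bounds the second, because $n$ fermions in $\square'$ have Neumann kinetic energy at least $cn^{5/3}-C$.

For (2.8), let $\mathcal N_w=\sum_iw(x_i)$ and $\Phi=e^{\mathcal N_w}\Psi$. By (2.6), $\mathfrak k(\Phi,\Phi)\le\langle\Phi,\mathcal N_w\Phi\rangle$. With $\kappa$ large, (2.9) gives

$$\sum_i\int w(x_i)|\nabla_i\Phi|^2+\langle\Phi,\mathcal N_w\Phi\rangle\le C_1\|\Phi\|^2 .$$

Splitting according to whether $\mathcal N_w\le2C_1$, we find $\|\Phi\|^2\le e^{4C_1}+\frac12\|\Phi\|^2$. Thus $\|\Phi\|\le C$. Now (2.8) follows from $e^{\mathcal N_w}\nabla_i\Psi=\nabla_i\Phi-\nabla w(x_i)\Phi$. ∎

For a point $x$ and a configuration $X=(x_j)$, let $d(x,X)$ be the distance from $x$ to $X$. Let $j_*=j_*(x,X)$ be the label of the nearest particle, which is unique almost everywhere. Put $I(x,X)=1(d(x,X)\le2\varepsilon)$.

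We shall use that a particle is the nearest neighbour of at most twelve others within distance $2\varepsilon$. Indeed, any two of those others subtend an angle of at least $60^\circ$ at it.

**Lemma 2.4.** *Let $u(x,X)=(a_{x\sigma}\Psi)(X)$. For almost every $x$,*

$$\int I\,\big(|\nabla_xu|^2+|\nabla_{j_*}u|^2+\varepsilon^{-2}|u|^2\big)\,dX\le C\varepsilon .\tag{2.10}$$

*Proof.* By translation invariance, it suffices to bound the average over $x$, summed over $\sigma$.

Split $a_{x\sigma}$ into momenta $|q|>2$ and $|q|\le2$. By (2.4), the first part contributes at most $C\varepsilon$ to the $\nabla_x$ term. The gradient of the second part is a bounded operator, of norm at most $C$, that anticommutes with all $a_{y\tau}$. Since $I$ is at most the number of particles within $2\varepsilon$ of $x$, this part contributes at most

$$C\sum_\tau\int_{|y-x|\le2\varepsilon}\|a_{y\tau}\Psi\|^2dy\le C\varepsilon^3 .$$

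The $\nabla_{j_*}$ term is at most twelve times the $\nabla_x$ term.

For the last term, it suffices to show that the pair density $\varrho(x,y)=\sum_{\tau,\tau'}\|a_{y\tau}a_{x\tau'}\Psi\|^2$ is bounded. We use a Schrödinger inequality in the manner of [HO]. Test the ground state equation with $\phi(x_1,x_2)\Psi$, where $\phi\ge0$ is smooth. Drop the nonnegative terms that involve the first two particles, and apply Lemma 2.2 to the others. This gives

$$E_N\int\phi|\Psi|^2\ge(E_N-C)\int\phi|\Psi|^2-\frac12\int(\Delta\phi)|\Psi|^2 .$$

Thus $\Delta\varrho\ge-C_2^2\varrho$ in the sense of distributions, for a universal $C_2$. The function $e^{C_2\xi}\varrho(x,y)$ is therefore subharmonic in $(x,y,\xi)$. The mean value inequality and (2.8) give $\varrho\le C$. ∎

### 2.3. Dressed operators

Put $W(x,X)=\sum_jV(x-x_j)$. Let $F(x,X)\in[0,1]$ be a translation-invariant $H^1$ function, symmetric in $X$, with

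$$\sup_X\int(|\nabla F|^2+WF^2)\,dx<\infty .$$

For $\Phi'\in\mathcal H_M$ and $\Phi\in\mathcal H_{M+1_\sigma}$, we write from now on

$$v(X)=\Phi'(X),\qquad u(x,X)=(a_{x\sigma}\Phi)(X).$$

Define the dressed annihilation operator by $\langle\Phi',A(g)\Phi\rangle=\int\bar gF\bar vu\,dx\,dX$.

At fixed $L$ this operator is bounded. By the Cauchy–Schwarz inequality in $x$, both $A(g)$ and $A(g)^*$ map form domains into form domains. Up to normalization, $A(g)^*\Phi'$ is the antisymmetrization of $gFv$, and the antisymmetrization may be omitted when pairing with $\Phi$.

For vectors in the form domains, the interactions within $X$ cancel in the difference below. One integration by parts in $x$ gives

$$\mathfrak h(A(g)^*\Phi',\Phi)-\mathfrak h(\Phi',A(g)\Phi)=\langle\Phi',A(-\Delta g)\Phi\rangle+\langle\Phi',R(g)\Phi\rangle,\tag{2.11}$$

where $R(g)$ is the form

$$\langle\Phi',R(g)\Phi\rangle=\int\Big[\bar v\,\nabla_xF\cdot(\bar g\nabla_xu-u\nabla\bar g)+\bar g\sum_j\nabla_jF\cdot(\bar v\nabla_ju-u\nabla_j\bar v)+\bar gWF\bar vu\Big].\tag{2.12}$$

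Take one of the two vectors to be a ground state $\Psi_M$, and put $\mu_M=E_{M+1_\sigma}-E_M$. We obtain

$$(K+|q|^2-\mu_{M-1_\sigma})A_q\Psi_M=-R_q\Psi_M,\qquad(K+\mu_M-|q|^2)A_q^*\Psi_M=R_q^*\Psi_M .\tag{2.13}$$

Our first choice of $F$ is the *rough dressing*

$$F(x,X)=\min\{1,(d(x,X)/\varepsilon-1)_+\}.$$

Let $\|g\|_*=\sup_x(1+|x|)^4(|g(x)|+|\nabla g(x)|)$.

**Lemma 2.5.** *For the rough dressing and admissible sectors,*

$$|\langle\Phi',R(g)\Phi\rangle|\le C\varepsilon^{1/2}\|g\|_*\|\Phi'\|_+\|\Phi\|_+,\qquad\|(A(g)-a(g))^\#\Xi\|\le C\varepsilon\|g\|_*\|\Xi\|_+ .$$

*Proof.* By a partition of unity, we may assume that $g$ is supported in some cube $\square$ and that $\|g\|_{C^1}\le1$. We have $WF=0$. Moreover, $F$ depends locally only on $x-x_{j_*}$, with gradient at most $I/\varepsilon$. Therefore

$$|\langle\Phi',R(g)\Phi\rangle|\le\frac1\varepsilon\int I\Big[|g||v|\big(|\nabla_xu|+|\nabla_{j_*}u|\big)+|g||u||\nabla_{j_*}v|+|\nabla g||u||v|\Big].\tag{2.14}$$

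Integrating first over $x$ and using (2.7) gives

$$\int_{x\in\square}I(|v|^2+|\nabla_{j_*}v|^2)\le C\varepsilon^3\|\Phi'\|_+^2 .$$

The nearest-neighbour bound and (2.7) give

$$\int_{x\in\square}I(|u|^2+|\nabla_xu|^2+|\nabla_{j_*}u|^2)\le C\|\Phi\|_+^2 .$$

The first claim follows by Cauchy–Schwarz.

For the second, let $n=\mathcal N_{\square'}(X)$. Then $\int_\square I\,dx\le\min\{1,C\varepsilon^3n\}\le C\varepsilon^2n^{2/3}$, so

$$|\langle\Phi',(A(g)-a(g))\Phi\rangle|\le C\varepsilon\int n^{1/3}|v|\,\|u\|_{L^2(\square)}\,dX .$$

We also have

$$\int(n+1)^k\|u\|_{L^2(\square)}^2dX\le\langle\Phi,(\mathcal N_{\square'}+1)^{k+1}\Phi\rangle\qquad(k\ge-1).\tag{2.15}$$

Apply (2.15) with $k=2/3$ for the operator itself, and with $k=-1$ for its adjoint. Then use (2.7). ∎

**Lemma 2.6.** *If $M$ and $M+1_\sigma$ are admissible, then $|\mu_M-k_\sigma^2|\le3\varepsilon^{1/4}$.*

*Proof.* Put $\theta=\varepsilon^{1/4}$, and suppose that $\mu_M>k_\sigma^2+3\theta$. Let $S$ be the set of lattice momenta with $k_\sigma^2+\theta\le|q|^2\le k_\sigma^2+2\theta$. On $S$ we have $\mu_M-|q|^2\ge\theta$.

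The second equation in (2.13), together with (2.1), (2.3) and Lemma 2.5, gives

$$L^{-3}\sum_{q\in S}\|a_q^*\Psi_M\|^2\le C\varepsilon\theta^{-2}.$$

By (2.4), the same sum with $a_q$ in place of $a_q^*$ is at most $C\varepsilon\theta^{-1}$. Adding the two yields $L^{-3}|S|\le C\varepsilon^{1/2}$. This contradicts $L^{-3}|S|\ge c\theta^{3/2}=c\varepsilon^{3/8}$.

Suppose instead that $\mu_M<k_\sigma^2-3\theta$. Then $k_\sigma^2>3\theta$, because $\mu_M\ge0$. The same argument applies to $\Psi_{M+1_\sigma}$, with the first equation in (2.13) and the shell $k_\sigma^2-2\theta\le|q|^2\le k_\sigma^2-\theta$. ∎

## 3. Momentum distribution: the leading contribution

We fix the parameters

$$\delta=\tfrac1{25000},\qquad m=\varepsilon^{-\delta},\qquad b=m^{-18},\qquad\Lambda=b^{-3}=m^{54},\tag{3.1}$$

and a time $0\le t\le m$. We treat two sets of lattice momenta in parallel:

$$S_{\rm out}=\{k_\sigma^2+m^{-1}\le|q|^2\le m^2\},\qquad S_{\rm in}=\{|q|^2\le k_\sigma^2-m^{-1}\}.$$

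- For $S=S_{\rm out}$, put $\varsigma=-1$, $X^\#=X$ and $\lambda_q=|q|^2-\mu_{N-1_\sigma}$.
- For $S=S_{\rm in}$, put $\varsigma=1$, $X^\#=X^*$ and $\lambda_q=\mu_N-|q|^2$.

In both cases $a_q^\#=\tilde a_q$ on $S$. Lemma 2.6 gives

$$|\lambda_q-e_\sigma(q)|\le3\varepsilon^{1/4},\qquad\lambda_q\ge(2m)^{-1}.\tag{3.2}$$

For a family of vectors we write $\|\Xi\|_S^2=L^{-3}\sum_{q\in S}\|\Xi_q\|^2$. The norm $\|\Xi\|_{S,-}$ is defined in the same way with $\|\cdot\|_-$.

### 3.1. Decomposition of the excitation vector

Let $f_0$ be the zero-energy scattering solution. We use the following standard properties, for which see [LY, Appendix A] and [LSS].

The function $f_0$ is radial and subharmonic. It satisfies $(1-\mathfrak a/|x|)_+\le f_0\le1$, with $f_0=1-\mathfrak a/|x|$ for $|x|\ge\varepsilon$. It has locally finite energy, and

$$\int(2\nabla f_0\cdot\nabla\psi+Vf_0\psi)=0$$

for every compactly supported $\psi\in H^1$ with $\int V|\psi|^2<\infty$.

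By subharmonicity, $r^2f_0'(r)$ is nonnegative and nondecreasing. Hence $f_0'(r)\le\mathfrak a/r^2$, and $rf_0'(r)\le\int_r^\infty f_0'\le1$.

Fix a smooth radial cutoff $0\le\zeta\le1$, equal to one for $|x|\le1/2$ and to zero for $|x|\ge1$. Put $f(x)=1-(1-f_0(x))\zeta(x/b)$. For the same test functions $\psi$,

$$\int(2\nabla f\cdot\nabla\psi+Vf\psi)=\int U\psi,\qquad U(x)=\mathfrak ab^{-3}U_1(x/b).\tag{3.3}$$

Here $U_1=-2\Delta((1-\zeta)/|x|)$ is smooth, radial and supported in the unit ball, and $\int U_1=8\pi$. Moreover,

$$0\le1-f\le\frac{\varepsilon\,1(|x|\le b)}{|x|},\qquad|\nabla f|\le\frac{C\varepsilon\,1(|x|\le b)}{|x|(|x|+\varepsilon)},\qquad\|U\|_1\le C\varepsilon .\tag{3.4}$$

From here through Subsection 5.2, $A$ and $R$ refer to the *Jastrow dressing* $F=\prod_jf(x-x_j)$. We shall see that $R(g)$ is close to

$$J(g)=\sum_\tau\int\bar g(x)U(x-y)\,a_{y\tau}^*a_{y\tau}a_{x\sigma}\,dx\,dy .\tag{3.5}$$

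For $r\ge0$, define the *excitation annihilators*

$$\alpha^\Lambda_{x\tau}(r)=L^{-3/2}\!\!\sum_{k_\tau<|p|\le\Lambda}\!\!e^{ip\cdot x-re_\tau(p)}a_{p\tau},\qquad\beta_{x\tau}(r)=L^{-3/2}\!\sum_{|p|\le k_\tau}\!e^{-ip\cdot x-re_\tau(p)}a_{p\tau}^*,$$

and likewise $\alpha^{2\Lambda}_{x\tau}(r)$. By the anticommutation relations and (2.2), each such operator $D$ satisfies

$$\|D\|\le C\Lambda^{3/2},\qquad\|D\Psi\|\le\mathcal Q,\qquad D\Psi_{FS}=0 .\tag{3.6}$$

Let $\gamma=\beta$ if $S=S_{\rm out}$, and $\gamma=\alpha^\Lambda$ if $S=S_{\rm in}$. Define

$$O_x(r)=-\sum_\tau\int U(x-y)\,\alpha_{y\tau}^{2\Lambda}(r)^*\,\gamma_{x\sigma}(r)^*\,\beta_{y\tau}(r)^*\,dy,$$

$$Z_q(r)=L^{-3/2}\int e^{i\varsigma q\cdot x}O_x(r)\,dx,\qquad Y_q=\int_0^\infty e^{-r\lambda_q}Z_q(r+t/2)\,dr .$$

Equation (2.13) reads $A_q^\#\Psi=\varsigma(K+\lambda_q)^{-1}R_q^\#\Psi$. Writing the resolvent as an integral of $P_r$, we obtain the exact decomposition

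$$P_{t/2}\tilde a_q\Psi=\varsigma Y_q\Psi+\mathcal E_{1,q}+\mathcal E_{2,q}+\mathcal E_{3,q}+\mathcal E_{4,q}\qquad(q\in S),\tag{3.7}$$

where

$$\begin{aligned}
\mathcal E_{1,q}&=P_{t/2}(a_q-A_q)^\#\Psi,\\
\mathcal E_{2,q}&=\varsigma P_{t/2}(K+\lambda_q)^{-1}(R_q-J_q)^\#\Psi,\\
\mathcal E_{3,q}&=\varsigma P_{t/2}(K+\lambda_q)^{-1}\big(J_q^\#-Z_q(0)\big)\Psi,\\
\mathcal E_{4,q}&=\varsigma\int_0^\infty e^{-r\lambda_q}\big(P_{r+t/2}Z_q(0)-Z_q(r+t/2)\big)\Psi\,dr .
\end{aligned}$$

### 3.2. Evaluation of the leading contribution

**Proposition 3.1.** *For large $L$,*

$$L^{-3}\sum_{q\in S}\big|\|Y_q\Psi\|^2-G^{\rm Bel}(q,t)\big|\le C\varepsilon^2m^{-3},\qquad\|Y\Psi\|_S\le C\varepsilon m^{5/2}.$$

*Proof.* **Step 1: replacing $\Psi$ by $\Psi_{FS}$.** For a function $\Gamma$ on $\mathbb T$, let $\|\Gamma\|_W=L^{-3}\sum_q|\hat\Gamma(q)|$. This norm is submultiplicative.

The numbers $\langle Z_q(r)\Psi,Z_q(r')\Psi\rangle$ are the Fourier coefficients of $x\mapsto\langle O_0(r)\Psi,O_x(r')\Psi\rangle$. Each $O_x$ is a superposition, of total weight at most $C\varepsilon$, of products of three excitation creators translated by $x$.

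Take two such products and normal-order them with respect to $\Psi_{FS}$. The fully contracted terms give the expectation in $\Psi_{FS}$. Each other term is a product of $k\le2$ contractions and a function

$$\Gamma(x)=\langle \mathsf D'_x\Psi,\mathsf D\Psi\rangle .$$

Here $\mathsf D$ and $\mathsf D'$ are products of $3-k$ annihilators, and $\mathsf D'_x$ is the translate of $\mathsf D'$.

Each contraction has $W$-norm at most $C\Lambda^3$. Decompose the two vectors according to total momentum. Cauchy–Schwarz and (3.6) then give

$$\|\Gamma\|_W\le\|\mathsf D'\Psi\|\,\|\mathsf D\Psi\|\le C\Lambda^{3(2-k)}\mathcal Q^2 .$$

Integrating over $r$ and $r'$ with (3.2), we find

$$L^{-3}\sum_{q\in S}\big|\|Y_q\Psi\|^2-\|Y_q\Psi_{FS}\|^2\big|\le C\varepsilon^2m^2\Lambda^6\mathcal Q^2\le C\varepsilon^2m^{-3}.\tag{3.8}$$

The last step uses (2.5) and (3.1).

**Step 2: the value in $\Psi_{FS}$.** Put $U_q(p)=\hat U(q-p)1(|p|\le\Lambda)$. For $q\in S$, momentum conservation makes the cutoff $2\Lambda$ inactive. Thus

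$$Y_q=\pm L^{-3}\sum_\tau\sum_{(p,p')\in\Sigma_{\sigma\tau}(q)}\frac{U_q(p)e^{-t\omega/2}}{\lambda_q+\omega}\,\tilde a_{q'\tau}^*\tilde a_{p\sigma}^*\tilde a_{p'\tau}^*,$$

where the sums run over lattice points. Consequently,

$$\|Y_q\Psi_{FS}\|^2=L^{-6}\sum_{\Sigma_{\sigma\bar\sigma}(q)}\frac{U_q(p)^2e^{-t\omega}}{(\lambda_q+\omega)^2}+\frac{L^{-6}}2\sum_{\Sigma_{\sigma\sigma}(q)}\frac{(U_q(p)-U_q(p'))^2e^{-t\omega}}{(\lambda_q+\omega)^2}.\tag{3.9}$$

By (3.2), replacing $\lambda_q$ by $e_\sigma(q)$ causes a relative error at most $Cm\varepsilon^{1/4}$. The summands are then bounded and compactly supported. They are uniformly Lipschitz away from finitely many hypersurfaces on which $|p|$, $|p'|$ or $|q'|$ is constant. Hence the Riemann sums converge as $L\to\infty$, uniformly in $q\in S$.

Write $\langle p\rangle=1+|p|$. On $\Sigma_{\sigma\tau}(q)$ we have

$$e_\sigma(q)+\omega\ge c\langle p\rangle^2/m,\qquad\langle p'\rangle\le C\langle p\rangle .$$

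For fixed $p$, the variable $p'$ ranges over a set of bounded volume. Therefore

$$\int_{\Sigma_{\sigma\tau}(q)}\frac{\langle p\rangle^{1/2}}{(e_\sigma(q)+\omega)^2}\,dp\,dp'\le Cm^2 .\tag{3.10}$$

By (3.3), $|U_q(p)-8\pi\mathfrak a|\le C\varepsilon\min\{1,bm\langle p\rangle\}$. So both $|U_q(p)^2-(8\pi\mathfrak a)^2|$ and $(U_q(p)-U_q(p'))^2$ are at most $C\varepsilon^2(bm\langle p\rangle)^{1/2}$.

Since $(8\pi\mathfrak a)^2/(2\pi)^6=\mathfrak a^2/\pi^4$, we conclude that, for large $L$,

$$\big|\|Y_q\Psi_{FS}\|^2-G^{\rm Bel}(q,t)\big|\le C\varepsilon^2m^2\big((bm)^{1/2}+m\varepsilon^{1/4}\big).$$

Now $L^{-3}|S|\le Cm^3$, so this bound and (3.8) give the first claim. The second follows because $G^{\rm Bel}\le C\varepsilon^2m^2$ on $S$, by (3.10). ∎

## 4. Structure of the error terms

We first remove the potential $V$ from $\mathcal E_2$. Write $f_j$, $\nabla f_j$, $U_j$ and $V_j$ for the values of $f$, $\nabla f$, $U$ and $V$ at $x-x_j$. Let $F_j$ be the product $F$ with the factor $f_j$ omitted, and $F_{jk}$ the product with $f_j$ and $f_k$ omitted.

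**Lemma 4.1.** *We have $\langle\Phi',(R(g)-J(g))\Phi\rangle=T_1+T_2+T_3$, where*

$$\begin{aligned}
T_1&=-2\sum_j\int F_j\,u\,\nabla f_j\cdot(\bar v\nabla\bar g-\bar g\nabla_j\bar v),\\
T_2&=-\sum_{j\ne k}\int F_{jk}\,\nabla f_j\cdot\nabla f_k\;\bar g\bar vu,\\
T_3&=-\sum_j\int U_j(1-F_j)\,\bar g\bar vu .
\end{aligned}$$

*Proof.* Let $\phi=\bar g\bar vu$. We have $\nabla_xF=\sum_jF_j\nabla f_j$ and $\nabla_jF=-F_j\nabla f_j$. Substituting into (2.12) gives

$$\langle\Phi',R(g)\Phi\rangle=T_1+\sum_j\int F_j\big[\nabla f_j\cdot(\nabla_x-\nabla_j)\phi+V_jf_j\phi\big].$$

Since $F_j$ does not depend on $x_j$,

$$F_j(\nabla_x-\nabla_j)\phi=2\nabla_x(F_j\phi)-(\nabla_x+\nabla_j)(F_j\phi)-\phi\nabla_xF_j .$$

The last term produces $T_2$. The middle term integrates to zero against $\nabla f_j$, which depends only on $x-x_j$. All these integrals converge absolutely, because $\nabla f\in L^2$ and because $|\nabla f|\le C/|x|$ allows the use of Hardy's inequality.

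Hardy's inequality also shows that, for almost every $X$, the function $x\mapsto F_j\phi$ is an allowed test function in (3.3). Thus the remaining terms equal $\sum_j\int U_jF_j\phi$. This is $\langle\Phi',J(g)\Phi\rangle+T_3$. ∎

We turn to $\mathcal E_3$. With $U_y=U(\cdot-y)$, (3.5) can be written as

$$J(g)^\#=-\sum_\tau\int a_{y\tau}^*\,a_\sigma(gU_y)^\#\,a_{y\tau}\,dy .\tag{4.1}$$

Define $\check J(g)^\#$ by making two changes in (4.1). Replace the last factor by $\beta_{y\tau}(0)^*$, and replace $gU_y$ by its projection onto momenta $|p|\le\Lambda$. The result is again covariant under translations.

**Lemma 4.2.** $\|(\check J^\#-Z(0))\Psi\|_S\le C\varepsilon\Lambda^3\mathcal Q$.

*Proof.* All operators in this proof are taken at $r=0$. For $|q|\le m$, momentum conservation restricts the first factor in $\check J_q^\#$ to momenta at most $\Lambda+m+1\le2\Lambda$. Hence $\check J_q^\#=L^{-3/2}\int e^{i\varsigma q\cdot x}\check O_x\,dx$, with

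$$\check O_x=-\sum_\tau\int U(x-y)\,\big((\alpha_{y\tau}^{2\Lambda})^*+\beta_{y\tau}\big)\big(\alpha_{x\sigma}^\Lambda+\beta_{x\sigma}^*\big)^\#\beta_{y\tau}^*\,dy .$$

Expand the product and move the annihilators to the right. Three kinds of terms result.

The term with three creators is $O_x(0)$.

The second kind consists of a contraction times a single creator. That creator is $\beta_\sigma^*$ when $S=S_{\rm out}$, and an $\alpha_\sigma^*$ when $S=S_{\rm in}$. Its momenta lie on the opposite side of the Fermi surface from $S$. These terms therefore have no Fourier component at $q\in S$.

Every remaining term ends with an annihilator, preceded by an operator of norm at most $C\Lambda^3$. By (3.6), their sum applied to $\Psi$ has norm at most $C\|U\|_1\Lambda^3\mathcal Q$ at each $x$. Parseval's identity completes the proof. ∎

## 5. Analysis of the error terms

In Subsections 5.1 and 5.2 we take $g=g_m$. This function is supported in the unit cube $\square$ centred at the origin, and $\|g\|_{C^1}\le Cm^4$.

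### 5.1. Analysis of $\mathcal E_1$ and $\mathcal E_2$

**Proposition 5.1.** $\|\mathcal E_1\|_S+\|\mathcal E_2\|_S\le C\varepsilon m^5b^{1/2}$.

*Proof.* By (2.1), (2.3) and (3.2), it suffices to prove

$$\|(A(g)-a(g))^\#\Psi\|+\|(R(g)-J(g))^\#\Psi\|_-\le C\varepsilon b^{1/2}\|g\|_{C^1}.\tag{5.1}$$

Normalize $\|g\|_{C^1}=1$. Only particles in $\square'$ contribute to the sums below. Let $n=\mathcal N_{\square'}(X)$.

We have $1-F\le\sum_j(1-f_j)$ and $\|1-f\|_2\le C\varepsilon b^{1/2}$. Therefore

$$|\langle\Phi',(A(g)-a(g))\Phi\rangle|\le C\varepsilon b^{1/2}\int n\,|v|\,\|u\|_{L^2(\square)}\,dX .$$

If $\Phi=\Psi$, use (2.15) with $k=2$. If $\Phi'=\Psi$, use it with $k=-1$. In both cases all powers of $n$ fall on $\Psi$, where (2.8) controls them. This bounds the first term in (5.1).

For the second term, put

$$\mathsf u(X)=\|u(\cdot,X)\|_{H^1(\square)},\qquad\mathsf v(X)^2=|v|^2+\sum_{x_j\in\square'}|\nabla_jv|^2 .$$

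Let $\|\cdot\|_{(n)}$ be the $L^2$ norm over configurations with exactly $n$ particles in $\square'$. Hardy's inequality on a cube gives $\|u/|\cdot-y|\|_{L^2(\square)}\le C\mathsf u$, uniformly in $y$. We now estimate the three terms of Lemma 4.1.

*The term $T_1$.* By (3.4), $\||x|\nabla f\|_2\le C\varepsilon b^{1/2}$. Hence $\int_\square|\nabla f_j||u|\,dx\le C\varepsilon b^{1/2}\mathsf u$, and

$$|T_1|\le C\varepsilon b^{1/2}\sum_nn\|\mathsf u\|_{(n)}\|\mathsf v\|_{(n)} .$$

*The term $T_2$.* Where $|x-x_j|\ge|x-x_k|$, (3.4) gives

$$|\nabla f_j|\le\frac{C\varepsilon}{|x-x_j|\,|x_j-x_k|}.$$

Also $\|\nabla f\|_2\le C\varepsilon^{1/2}$. Treating the complementary region symmetrically, we obtain

$$\int_\square|\nabla f_j||\nabla f_k||u|\,dx\le\frac{C\varepsilon^{3/2}\,\mathsf u}{|x_j-x_k|}.$$

Now apply Hardy's inequality to $v$ in the variable $x_j\in\square'$. The number $n$ is constant as $x_j$ varies in that cube. This gives

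$$|T_2|\le C\varepsilon^{3/2}\sum_nn^2\|\mathsf u\|_{(n)}\|\mathsf v\|_{(n)} .$$

*The term $T_3$.* For $k\ne j$,

$$\int_\square|U_j|(1-f_k)|u|\,dx\le C\varepsilon\|U\|_2\,\mathsf u\le C\varepsilon^2b^{-3/2}\mathsf u .$$

Thus $T_3$ obeys the bound for $T_2$ with prefactor $C\varepsilon^2b^{-3/2}$.

Since $b\ge\varepsilon^{1/2}$, all three prefactors are at most $C\varepsilon b^{1/2}$. Apply Cauchy–Schwarz in $n$, and put the weight $n^2$ on whichever of $\Phi,\Phi'$ equals $\Psi$. That factor is bounded by (2.8). By (2.7), the other factor is bounded by $C$ times the $\|\cdot\|_+$ norm of the test vector. This proves (5.1). ∎

### 5.2. Analysis of $\mathcal E_3$

**Proposition 5.2.** $\|\mathcal E_3\|_S\le C\varepsilon m^5(b^{1/2}+\Lambda^3\mathcal Q)$.

*Proof.* Pair (4.1) with a test vector $\Xi$. Only $y\in\square'$ contributes, and (2.7) gives

$$\int_{\square'}\|a_{y\tau}\Xi\|\,dy\le C\|\Xi\|_+ .$$

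By (2.2), $\|(a_{y\tau}-\beta_{y\tau}(0)^*)\Psi\|\le\mathcal Q$. So replacing the last factor in (4.1) costs at most $C\mathcal Q\sup_y\|gU_y\|_2\|\Xi\|_+$.

Next, $\|\beta_{y\tau}(0)\|\le C$. So projecting $gU_y$ costs at most $C\Lambda^{-1}\sup_y\|\nabla(gU_y)\|_2\|\Xi\|_+$. By (3.3), we obtain

$$\|(J(g)-\check J(g))^\#\Psi\|_-\le C\varepsilon m^4\big(b^{-3/2}\mathcal Q+b^{-5/2}\Lambda^{-1}\big).$$

Recall that $\Lambda=b^{-3}$. By (2.3) and Lemma 4.2,

$$\|(J^\#-Z(0))\Psi\|_{S,-}\le C\varepsilon m^4(b^{1/2}+\Lambda^3\mathcal Q).$$

The resolvent contributes a factor $Cm$, by (2.1) and (3.2). ∎

### 5.3. Analysis of $\mathcal E_4$

In this subsection and the next, $A$ and $R$ refer again to the rough dressing.

**Proposition 5.3.** *Let $D(r)$ be one of $\alpha^\Lambda_{x\tau}(r)$, $\alpha^{2\Lambda}_{x\tau}(r)$, $\beta_{x\tau}(r)$. For $r>0$, as operators between admissible sectors,*

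$$\|P_rD(0)^*-D(r)^*P_r\|\le C\Lambda^8\varepsilon^{1/36}(r^5+r^{-1/2}).$$

*Proof.* We may take $x=0$. Consider first $\alpha^\Lambda$.

Approximate the indicator of $\{k_\tau<|p|\le\Lambda\}$ from below by a smooth function $\phi\ge0$. We take $\phi=1$ at distance at least $\theta$ from the complement of that set, with derivatives of order $k$ bounded by $C_k\theta^{-k}$. Define $h_s$ on $\mathbb T$ by $\hat h_s=e^{-se_\tau}\phi$. Then, for large $L$,

$$\|D(s)^*-a_\tau^*(h_s)\|\le C\Lambda\theta^{1/2},\qquad\|h_s\|_*\le C\Lambda^8\theta^{-4}(1+s)^4 .\tag{5.2}$$

The first bound is the $L^2$ norm of the boundary layer. The second follows from Poisson summation and four integrations by parts in $p$.

Let $\Phi\in\mathcal H_M$ and $\Xi\in\mathcal H_{M+1_\tau}$ be unit vectors, and put

$$\varphi(s)=\langle P_{r-s}\Xi,A(h_s)^*P_s\Phi\rangle,\qquad0<s<r,$$

with $A$ taken for spin $\tau$. Since $\partial_sh_s=(\Delta+k_\tau^2)h_s$, identity (2.11) gives

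$$\varphi'(s)=\big\langle P_{r-s}\Xi,\big[(k_\tau^2-E_{M+1_\tau}+E_M)A(h_s)^*+R(h_s)^*\big]P_s\Phi\big\rangle .$$

By Lemmas 2.5 and 2.6 and by (2.1),

$$|\varphi'(s)|\le C\varepsilon^{1/4}\|h_s\|_*(1+s^{-1/2})(1+(r-s)^{-1/2}).$$

As $s\downarrow0$, the vector $P_s\Phi$ tends to the projection of $\Phi$ onto the closure of $\mathcal D_M$. This projection can be omitted, since $A(h_0)P_r\Xi\in\mathcal D_M$. The same reasoning applies as $s\uparrow r$. Integration over $s$ therefore gives

$$\|P_rA(h_0)^*-A(h_r)^*P_r\|\le C\varepsilon^{1/4}(1+r)\sup_{s\le r}\|h_s\|_* .$$

By Lemma 2.5 and (2.1), replacing $A$ by $a$ costs at most $C\varepsilon(1+r^{-1/2})\sup_{s\le r}\|h_s\|_*$. Now use (5.2) with $\theta=\varepsilon^{1/18}$. For this choice, $\varepsilon^{1/4}\theta^{-4}=\theta^{1/2}=\varepsilon^{1/36}$.

The case of $\alpha^{2\Lambda}$ is identical. For $\beta$, let $\phi$ approximate the indicator of $B_\tau$, so that $\partial_sh_s=-(\Delta+k_\tau^2)h_s$. Use $A(h_s)$ in place of $A(h_s)^*$ in $\varphi$. The operator in $\varphi'$ becomes $(\mu-k_\tau^2)A(h_s)-R(h_s)$, where $\mu$ is the difference of the two ground state energies. The same estimates apply. ∎

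**Corollary 5.4.** $\|\mathcal E_4\|_S\le C\varepsilon m^6\Lambda^{11}\varepsilon^{1/36}$.

*Proof.* Move $P_r$ through the three factors of $O_0(0)$, one at a time. All intermediate sectors are admissible, and $P_r\Psi=\Psi$. Parseval's identity, Proposition 5.3 and (3.6) give

$$\|(P_rZ(0)-Z(r))\Psi\|_S\le\|(P_rO_0(0)-O_0(r))\Psi\|\le C\varepsilon\Lambda^{11}\varepsilon^{1/36}(r^5+r^{-1/2}).$$

Replace $r$ by $r+t/2$ and integrate against $e^{-r/(2m)}$. Minkowski's inequality and $t\le m$ give the claim. ∎

### 5.4. Analysis of large momenta

**Proposition 5.5.** *For $2\le\ell\le\varepsilon^{-1}$, we have $L^{-3}\sum_{|q|\ge\ell}n_\sigma(q)\le C\varepsilon^2/\ell$.*

*Proof.* Use (2.14) with $\Phi=\Psi$ and $g=g_\ell$. Let $h$ be $|g|$ or $|\nabla g|$. We have

$$\int hI\,dx\le\sum_j(h*1_{|\cdot|\le2\varepsilon})(x_j).$$

Young's inequality, the Sobolev inequality on $\square'$ and (2.7) then give

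$$\int hI|v|^2\le C\varepsilon^3\|h\|_{3/2}\|\Phi'\|_+^2 .$$

Similarly, $\int|g|I|\nabla_{j_*}v|^2\le C\varepsilon^3\|g\|_\infty\|\Phi'\|_+^2$.

The norms of $g$ satisfy

$$\|g\|_1=1,\quad\|g\|_{3/2}+\|\nabla g\|_1\le C\ell,\quad\|\nabla g\|_{3/2}\le C\ell^2,\quad\|g\|_\infty\le C\ell^3 .$$

Apply Cauchy–Schwarz in (2.14) with the weights $|g|I$ and $|\nabla g|I$, and bound the factors containing $u$ by (2.10). The result is

$$\|R(g)\Psi\|_-\le C(\varepsilon\ell^{1/2}+\varepsilon^2\ell^{3/2})\le C\varepsilon\ell^{1/2}.$$

Moreover, (2.10) gives

$$\|(A(g)-a(g))\Psi\|\le\int|g(x)|\,\|Iu(x,\cdot)\|\,dx\le C\varepsilon^{3/2}.$$

For $|q|\ge\ell$, Lemma 2.6 gives $|q|^2-\mu_{N-1_\sigma}\ge\ell^2/2$. By (2.13), (2.1) and (2.3),

$$L^{-3}\sum_{\ell\le|q|\le2\ell}n_\sigma(q)\le C\big(\ell^{-2}\varepsilon^2\ell+\varepsilon^3\big)\le C\varepsilon^2/\ell .$$

Sum this over dyadic shells up to $\varepsilon^{-1}$. By (2.4), the momenta $|q|\ge\varepsilon^{-1}$ contribute at most $C\varepsilon^3$. ∎

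## 6. Conclusion of the proof of Theorem 1.1

Estimate (1.6) is Proposition 5.5.

For (1.5), let $\mathcal E=\mathcal E_1+\dots+\mathcal E_4$. By (2.5) and (3.1),

$$m^5b^{1/2}=m^{-4},\qquad m^5\Lambda^3\mathcal Q\le Cm^{-4},\qquad m^6\Lambda^{11}\varepsilon^{1/36}=m^{600-25000/36}\le m^{-4}.$$

Propositions 5.1 and 5.2 and Corollary 5.4 therefore give $\|\mathcal E\|_S\le C\varepsilon m^{-4}$.

We have $G(q,t)=\|P_{t/2}\tilde a_q\Psi\|^2$. The decomposition (3.7), Cauchy–Schwarz and Proposition 3.1 yield

$$L^{-3}\sum_{q\in S}|G(q,t)-G^{\rm Bel}(q,t)|\le\|\mathcal E\|_S\big(\|\mathcal E\|_S+2\|Y\Psi\|_S\big)+C\varepsilon^2m^{-3}\le C\varepsilon^2m^{-3/2}$$

for both $S=S_{\rm in}$ and $S=S_{\rm out}$.

It remains to treat $|q|>m$. There $0\le G(q,t)\le n_\sigma(q)$, and (1.4) gives $G^{\rm Bel}(q,t)\le C\varepsilon^2|q|^{-4}$. By Proposition 5.5, these momenta contribute at most $C\varepsilon^2/m=C\varepsilon^{2+\delta}$. Restoring $k_F$ proves (1.5). ∎

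## Appendix A. Comparison with the work of Belyakov and Tan

We prove Corollary 1.2. For $\rho_\uparrow=\rho_\downarrow$, the quotient $n_\sigma^{\rm Bel}(q)/(k_F\mathfrak a)^2$ depends only on $|q|/k_F$. It was evaluated in closed form in [Be], with corrections in [SM]. We need only the one-sided limits of that closed form:

$$\lim_{|q|\uparrow k_F}\frac{n_\sigma^{\rm Bel}(q)}{(k_F\mathfrak a)^2}=\frac2{\pi^2}\Big(\log2+\frac13\Big),\qquad\lim_{|q|\downarrow k_F}\frac{n_\sigma^{\rm Bel}(q)}{(k_F\mathfrak a)^2}=\frac2{\pi^2}\Big(\log2-\frac13\Big).$$

The two shells in Corollary 1.2 lie in the range of (1.5). For large $L$, each contains at least $c\eta k_F^3L^3$ lattice points. The averages of $n_\sigma$ and $n_\sigma^{\rm Bel}$ over either shell therefore differ by $O(\varepsilon^{2+\delta/2})$.

The occupation number is $1-n_\sigma$ on the inner shell and $n_\sigma$ on the outer one. Adding the two limits above gives the first assertion.

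For $|q|>3k_F$, the constraint on $q'$ in (1.4) is automatic, and $e_\sigma(q)+\omega=2|q|^2(1+O(k_F/|q|))$. Since $B_\tau$ has volume $(2\pi)^3\rho_\tau$,

$$n_\sigma^{\rm Bel}(q)=\frac{(4\pi\mathfrak a)^2\rho_\uparrow\rho_\downarrow}{|q|^4}\big(1+O(k_F/|q|)\big).$$

The numerator is the low-density value of Tan's contact [Ta]. The contribution of this expression from $|q|\ge k_F/\eta$ is of order $k_F^3\varepsilon^2\eta$, while the error in (1.5) is $O(k_F^3\varepsilon^2\eta^2)$. This gives the second assertion. ∎
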